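\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CCC}{\mathcal C}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\MMM}{\mathcal M}
\newcommand{\NNN}{\mathcal N}
\newcommand{\PPP}{\mathcal P}
\newcommand{\RRR}{\mathcal R}
\newcommand{\UUU}{\mathcal U}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\e}{\varepsilon}
\newcommand{\hS}{\widehat S}
\newcommand{\hp}{\hat p}
\newcommand{\hq}{\hat q}
\newcommand{\ho}{\hat o}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[theo]{Remark}

\begin{document}

\title[The wind-tree model: return exponent]{The Ehrenfest wind-tree model: return exponent, orbit closures, exceptional directions}
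\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We measure the recurrence of the periodic wind-tree billiard. For every size of the rectangular obstacles there is an exponent $\rho\in(0,1)$ such that almost every trajectory spends, before time $T$, a time $T^{\rho+\frac32(1-\rho)\alpha+o(1)}$ within distance $T^\alpha$ of its starting point, for $0\le\alpha\le2/3$. The closure of almost every trajectory has Hausdorff dimension $1+\rho$. The exponent is the same for all but countably many sizes. The set of non-recurrent directions has Hausdorff dimension less than one, uniformly in the size.
\end{abstract}

\keywords{Billiards, recurrence, diffusion, Hausdorff dimension, translation surfaces}
\maketitle

\section{Introduction}

The wind-tree model was devised by P.~and T.~Ehrenfest \cite{EhEh} as a testing ground for kinetic theory. In its periodic form, due to Hardy and Weber \cite{HaWe}, a particle bounces among identical rectangles centered at the points of $\Z^2$, with sides parallel to the axes.

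Hubert, Leli\`evre and Troubetzkoy \cite{HLT} proved recurrence in almost every direction when both side lengths are fractions of the form odd/even, and for a residual set of side lengths. Avila and Hubert \cite{AvHu} obtained it for all side lengths; see \cite{FrHu} for related tables. Delecroix \cite{De} found divergent directions. Delecroix, Hubert and Leli\`evre \cite{DHL} showed that the largest displacement grows with exponent $2/3$, and Barazer \cite{Ba} treated the average displacement. Fr\k{a}czek and Ulcigrai \cite{FrUl} proved that the flow is not ergodic in almost every direction. Tumarkin \cite{Tu} asked what the orbit closures are. He showed that they have dimension less than $2$ in certain self-similar directions, which form a countable set.

These recurrence theorems give no rate, and only say that the exceptional directions have measure zero. Here we find the law governing the number of returns, relate it to diffusion and to orbit closures, and bound the dimension of the exceptional set. We make no assumption on the obstacles.

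\subsection{Statement of results}

For $(a,b)\in(0,1)^2$, let $T_{a,b}$ be the table with obstacles of size $a\times b$, and let $\phi^\theta$ be the billiard flow in direction $\theta$. The flow is \emph{recurrent} if almost every point of its phase space comes back to each of its neighborhoods at arbitrarily large times. Given $\theta$ and a starting point $z$, put
\[
N(T,R)=\operatorname{Leb}\{t\in[0,T]:\dist(\phi^\theta_tz,z)\le R\}.
\]

\begin{theo}\label{main}
For every $(a,b)\in(0,1)^2$ there is a number $\rho=\rho(a,b)\in(0,1)$ such that, for almost every $\theta$ and almost every $z\in T_{a,b}$:
\begin{itemize}
\item for every $R>0$, $\displaystyle\lim_{T\to\infty}\frac{\log N(T,R)}{\log T}=\rho$;
\item for every $\alpha\in[0,2/3]$, $\displaystyle\lim_{T\to\infty}\frac{\log N(T,T^\alpha)}{\log T}=\rho+\frac32(1-\rho)\alpha$;
\item the closure of the trajectory of $z$ has Hausdorff dimension $1+\rho$.
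\end{itemize}
\end{theo}

The second point interpolates between recurrence ($\alpha=0$) and diffusion ($\alpha=2/3$). Together with the upper bound of \cite{DHL}, it shows that $\dist(\phi^\theta_tz,z)=t^{2/3+o(1)}$ along a set of times of density one.

A polynomial rate of return persists far beyond almost every direction.

\begin{theo}\label{exceptional}
There are absolute constants $\delta_0<1$ and $\rho_0>0$ such that, for every $(a,b)\in(0,1)^2$ and every $\theta$ outside a set of Hausdorff dimension at most $\delta_0$:
\begin{itemize}
\item the flow $\phi^\theta$ on $T_{a,b}$ is recurrent;
\item for almost every $z$ and every $R>0$, $\displaystyle\liminf_{T\to\infty}\frac{\log N(T,R)}{\log T}\ge\rho_0$.
\end{itemize}
\end{theo}

By \cite{De}, one cannot take $\delta_0<1/2$.

Unfolding $T_{a,b}$ gives an infinite translation surface $X_{a,b}$, which covers an L-shaped surface $Y_{a,b}$ of genus two. The exponent depends on $(a,b)$ only through the $\SL_2(\R)$-orbit closure of $Y_{a,b}$, with its Weierstrass points labelled.

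\begin{coro}\label{parameters}
There is $\rho_*\in(0,1)$ such that:
\begin{itemize}
\item $\rho(a,b)=\rho_*$ unless $Y_{a,b}$ is a Veech surface, hence for all but countably many $(a,b)$;
\item for each $\e>0$, the surfaces $Y_{a,b}$ with $|\rho(a,b)-\rho_*|>\e$ lie on finitely many Teichm\"uller curves.
\end{itemize}
\end{coro}

The inequality $\rho<1$ comes from a statement about all trajectories, which gives the conclusion of \cite[Theorem 1.1]{Tu} in almost every direction.

\begin{theo}\label{closures}
For every $(a,b)$ there is $\delta_1<2$ such that, in almost every direction, the closure of every trajectory on $X_{a,b}$ has Hausdorff dimension at most $\delta_1$.
\end{theo}

\begin{remk}
We obtain $\rho$ as a limit of integrals over moduli space, see \eqref{eq:rho}. We do not have a closed formula for it, and we do not determine the best $\delta_0$.
\end{remk}

\subsection{Reader's guide}

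We work on a $\Z^4$-cover of a compact surface, which is compatible with renormalization. Returns on this cover can be added when they occur at different scales. Their numbers therefore multiply, which gives the lower bounds.

The upper bounds are the main difficulty, since displacements at different scales could cancel. We show that a given total displacement has only subpolynomially many decompositions into scales. The proof compares two appearances of the exponent $2/3$: in the number of displacements available at one scale, and in the range of their sums.

Several ingredients are borrowed. The symmetric closed trajectories come from \cite{HLT} and \cite{AvHu}. The invariant functions attached to stable classes appear in \cite{FrUl} and \cite{Tu}, after \cite{MMY}, and \cite{Tu} uses their level sets to bound orbit closures. The count of decompositions uses an injection of the kind found in Ruzsa's sumset inequalities \cite{Ru}, followed by the mass transport principle \cite{BLPS}. The quantity $1-\rho$ is an analogue of Garsia's entropy \cite{Ga}.

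\section{Background}

\subsection{Translation surfaces}

On a translation surface $S$, we write $\phi_y$ for the vertical flow and $\psi_x$ for the horizontal flow. Horizontal and vertical segments are always assumed to contain no singularity.

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\theta$ be the rotation making the direction $\theta$ vertical. We view $S_t=g_tS$ as the same surface with a new metric $d_t$, which we also lift to covers. The flows $\phi$ and $\psi$ keep the parametrization given by $d_0$.

For $c\in H^1(S,\R)$, let $\|c\|_t$ be the supremum over loops $\gamma$ of $|c(\gamma)|$ divided by the $d_t$-length of $\gamma$. This norm is comparable to the Hodge norm over compact subsets of a stratum. Both $\log\|c\|_t$ and $\log\diam S_t$ are $1$-Lipschitz in $t$.

Suppose $\diam S_t+1\le D$ and fix $o\in S$. Cutting loops into pieces of length at most $1$ shows that
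\begin{equation}\label{eq:loops}
\parbox{0.8\linewidth}{the loops at $o$ of $d_t$-length at most $2D$ generate $H_1(S,\Z)$, and for each $c$ one of them satisfies $|c(\gamma)|\ge\|c\|_t$.}
\end{equation}

\subsection{The wind-tree surfaces}

We refer to \cite{DHL} for the following facts. The surface $X_{a,b}$ consists of four copies of $T_{a,b}$, and $S_{a,b}=X_{a,b}/\Z^2$ has genus $5$. The reflections of the table which change the sign of the first and second coordinate induce translation automorphisms $\tau_1,\tau_2$ of $S_{a,b}$. They generate a freely acting Klein group, with quotient $Y_{a,b}\in\HHH(2)$. We rescale the table so that $S_{a,b}$ has area one; this changes no exponent.

Let $\GGG$ be the connected space of deformations, of fixed area, of $Y_{a,b}$ in $\HHH(2)$ with labelled Weierstrass points. The labels determine the fourfold cover, and we denote a point of $\GGG$ by this cover $S$. Let $\GGG'$ be the space obtained by marking one more point. We write its elements $(S,p)$, with $p\in S$ a lift of that point. As usual, we regard $\GGG$ and $\GGG'$ as affine invariant submanifolds of strata with marked points, and apply the results quoted below in those strata.

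For $m=1,2$, let $W_m\subset H^1(S,\R)$ be the subspace on which $\tau_m$ acts by $-1$ and the other generator acts trivially. It is a rational plane. Let $\Lambda_m$ and $\Lambda$ be the images of $H_1(S,\Z)$ in $W_m^*$ and in $(W_1\oplus W_2)^*$. They are lattices of ranks $2$ and $4$. Let $\hS\to S$ be the cover with group $\Lambda$. Hats denote lifts of points to $\hS$. Since $\hS$ is a normal cover of the genus two surface, the choice of lift will not matter.

A \emph{potential} for $c\in W_1\oplus W_2$ is a continuous function $P:\hS\to\R$ with $P(\zeta\hq)=P(\hq)+c(\zeta)$ for all $\zeta\in\Lambda$. The surface $\hS_{a,b}$ covers $X_{a,b}$, so position in the table defines a $1$-Lipschitz map $\pi=(\pi_1,\pi_2):\hS_{a,b}\to\R^2$. Each $\pi_m$ is a potential for a class $f_m\in W_m$, which is a nonzero multiple of an integer class.

\subsection{Typical directions}

Let $\MMM\subset\GGG$ be the orbit closure of $S_{a,b}$, and put $\lambda=2/3$. We use four results.

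\begin{enumerate}
\item[(A)] \cite{EsMi,EMM} Orbit closures are affine invariant submanifolds. There are countably many of these, and each supports an ergodic $\SL_2(\R)$-invariant affine probability measure. We write $\mu$ for that of $\MMM$.
\item[(B)] \cite[Theorem 1.1]{ChEs} For every surface $S$ and almost every $\theta$, the path $(g_tr_\theta S)_{t\ge0}$ equidistributes in the orbit closure of $S$.
\item[(C)] \cite{DHL}, \cite[Theorem 1.2]{ChEs} The Lyapunov exponents of $\mu$ on each $W_m$ are $\pm\lambda$. The conclusion of Oseledets' theorem holds at $r_\theta S_{a,b}$ for almost every $\theta$.
\item[(D)] \cite[Theorem 1.1]{AAEKMU} Let $\NNN$ be an affine invariant submanifold with measure $\nu$, let $\varphi$ be bounded and continuous, and let $\e>0$. There are $\delta<1$ and finitely many proper affine invariant submanifolds of $\NNN$ such that, for $S\in\NNN$ outside them, the set of $\theta$ with
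\[
\limsup_{t\to\infty}\Bigl|\frac1t\int_0^t\varphi(g_sr_\theta S)\,ds-\int\varphi\,d\nu\Bigr|\ge\e
\]
has Hausdorff dimension at most $\delta$.
\end{enumerate}

Call $S\in\MMM$ \emph{generic} if $(S_t)_{t\ge0}$ equidistributes for $\mu$ and each $W_m$ has a basis $c^+,c^-$ with $\|c^\pm\|_t=e^{\pm\lambda t+o(t)}$. Equidistribution implies that the gaps between visits to a large compact set before time $t$ are $o(t)$. Hence $\diam S_t=e^{o(t)}$, and our norm has the same exponents as the Hodge norm. Thus $\mu$-almost every surface is generic, and so is $r_\theta S_{a,b}$ for almost every $\theta$.

Let $\MMM'$ be the preimage of $\MMM$ in $\GGG'$. Its affine measure $\mu'$ is $\mu$ times area.

\begin{lemma}\label{typical}
For almost every $\theta$, the surface $S=r_\theta S_{a,b}$ is generic and, for almost every $p\in S$ and every integer $n\ge1$, the sequence $(g_{jn}(S,p))_{j\ge0}$ equidistributes for $\mu'$.
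\end{lemma}

We call such $\theta$ and $p$ \emph{typical}, discarding also the points on singular horizontal or vertical leaves.

\begin{proof}
Let $\NNN$ be the orbit closure of $(S_{a,b},p)$. By (B), its measure projects to $\mu$. The projection $\MMM'\to\MMM$ is linear in period coordinates, with kernel of complex dimension one. So either $\NNN=\MMM'$, or $\NNN\to\MMM$ has countable fibers. By (A), the second case occurs for at most countably many $p$. Then (B) and Fubini's theorem give equidistribution in continuous time.

Any limit $\nu$ of the discrete averages is $g_n$-invariant and satisfies $\frac1n\int_0^n(g_s)_*\nu\,ds=\mu'$. By Moore's theorem $\mu'$ is ergodic for $g_n$, hence extremal, so $\nu=\mu'$.
\end{proof}

\subsection{Potentials}

\begin{lemma}\label{potential}
Let $S$ be generic, and let $c\in W_m$ satisfy $\|c\|_t=e^{\pm\lambda t+o(t)}$. There is a potential $P$ for $c$ such that, for each $C$,
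\[
\sup\{|P(\hq)-P(\hq')|:d_t(\hq,\hq')\le C\}\le e^{\pm\lambda t+o(t)}.
\]
For the sign $+$, every potential has this property.
\end{lemma}

\begin{proof}
Fix $\ho$. For each integer $j\ge0$ and each $q\in S$, choose a $d_j$-shortest path from $o$ to $q$ and lift it from $\ho$. Write $\hq$ as the translate of its endpoint by $\zeta\in\Lambda$, and set $P_j(\hq)=c(\zeta)$. Then
\begin{align*}
|P_{j+1}-P_j|&\le\|c\|_j(\diam S_j+e\diam S_{j+1})=e^{\pm\lambda j+o(j)},\\
|P_j(\hq)-P_j(\hq')|&\le\|c\|_j\bigl(d_j(\hq,\hq')+2\diam S_j\bigr).
\end{align*}
For the sign $+$, any potential differs from $P_0$ by a bounded function, and we sum the first inequality over $j<\lfloor t\rfloor$. For the sign $-$, we take $P=\lim P_j$ and sum over $j\ge\lfloor t\rfloor$. In both cases the second inequality, with $j=\lfloor t\rfloor$, gives the estimate. For the sign $-$ the estimate implies continuity, since $d_t\le e^td_0$.
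\end{proof}

Let $\theta$ be typical and $S=r_\theta S_{a,b}$. Nonzero integer classes have norm bounded below over compact sets, so $f_m$ has exponent $+\lambda$. Choose $c_m\in W_m$ of exponent $-\lambda$, and let $u_m$ be its potential from Lemma~\ref{potential}. With $u=(u_1,u_2)$, we have for each $C$
\begin{equation}\label{eq:holder}
d_t(\hq,\hq')\le C\ \Longrightarrow\
\begin{cases}|\pi(\hq)-\pi(\hq')|\le e^{\lambda t+o(t)},\\ |u(\hq)-u(\hq')|\le e^{-\lambda t+o(t)}.\end{cases}
\end{equation}
Letting $t\to\infty$ shows that $u$ is constant on vertical segments.

\section{Proof of Theorem \ref{main}}

In this section we prove the three assertions with some $\rho\in[0,1]$. The strict inequalities $0<\rho<1$ are proved in Section~\ref{sec:porous}.

\subsection{Adding returns}

Fix $r\in(0,1/3)$ and $(S,p)\in\GGG'$. A \emph{return} is a pair $(x,y)\in\R^2$ with $\phi_y\hp=\psi_x\hp$ in $\hS$. Let $\RRR(s,t)$ be the set of returns with $|x|<re^{-s}$ and $|y|<re^t$. It contains $(0,0)$.

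Consider the flat rectangle $|x|\le10re^{-t}$, $|y|\le10re^t$ centered at $p$. The time $t$ is \emph{clear} if this rectangle is immersed in $S$ without meeting a singularity. It is \emph{simple} if the rectangle is moreover embedded.

\begin{lemma}\label{adding}
\begin{enumerate}
\item[(a)] If $s$ is simple, distinct returns with $|x|<re^{-s}$ have $y$-coordinates more than $10re^s$ apart. In particular $\#\RRR(s,t)\le e^{t-s}$ for $t\ge s+1$. If $t$ is simple, distinct returns with $|y|<re^t$ have $x$-coordinates more than $10re^{-t}$ apart.
\item[(b)] For $1\le j\le k$, let $s_j$ be simple and $t_j$ clear, with $s_j+1\le t_j\le s_{j+1}$. Choose $(x_j,y_j)\in\RRR(s_j,t_j)$. Then $(x,y)=\sum_j(x_j,y_j)$ is a return, with $|x|<2re^{-s_1}$ and $|y|<2re^{t_k}$. The sign of $y$ is that of the last nonzero $y_j$. Different choices give values of $y$ at least $6re^{s_1}$ apart.
\end{enumerate}
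\end{lemma}

\begin{proof}
Two returns $(x,y)$ and $(x',y')$ satisfy $\phi_{y'-y}\psi_x\hp=\psi_{x'}\hp$. If $|y'-y|\le10re^s$, this identity takes place in the embedded rectangle, so the returns coincide. The other case of (a) is symmetric.

For (b), summing geometric series gives
\begin{equation}\label{eq:tails}
\sum_{i>j}|x_i|<2re^{-t_j},\qquad\sum_{i<j}|y_i|<2re^{s_j},
\end{equation}
and also the bounds on $|x|$ and $|y|$. Suppose $(x',y')=\sum_{i>j}(x_i,y_i)$ is a return. As $t_j$ is clear, $\phi_{y_j}$ and $\psi_{x'}$ commute at $\hp$. Therefore
\[
\phi_{y_j+y'}\hp=\phi_{y_j}\psi_{x'}\hp=\psi_{x'}\phi_{y_j}\hp=\psi_{x'+x_j}\hp,
\]
and descending induction shows that $(x,y)$ is a return. The assertions on sign and separation follow from (a) and \eqref{eq:tails}, applied at the last index where $y_j\neq0$, or where the two choices differ.
\end{proof}

\subsection{A closed trajectory}

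The next lemma is essentially the geometric input of \cite{AvHu}, and its symmetry argument is that of \cite{HLT}. We include a proof.

\begin{lemma}\label{closed}
For every $(a,b)$, the surface $\hS_{a,b}$ has a closed trajectory avoiding the singularities.
\end{lemma}

\begin{proof}
In the original table, use the coordinates
\[
X=\frac{x-a/2}{1-a},\qquad Y=\frac{y-1+b/2}{1-b}.
\]
This change preserves the reflection law on the walls. Put $a'=\frac a{2(1-a)}$, $b'=\frac b{2(1-b)}$ and $k=\lfloor a'b'\rfloor+1$. The corridor between the obstacles at $(0,0)$ and $(0,1)$ becomes $[-2a',0]\times[-1,0]$. The midpoint $F$ of the left side of the obstacle at $(1,1)$ becomes $(1,b')$.

Shoot from $F$ towards $(-a',-k)$. The line reaches $X=0$ at height $(a'b'-k)/(1+a')\in(-1,0)$, so it enters the corridor without meeting an obstacle. Unfolding the corridor, we see that it reaches $X=-a'$ on a wall. It thus arrives at the midpoint $E$ of a horizontal side, having met no corner.

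Parametrize the full trajectory so that $\gamma(0)=E$ and $\gamma(l)=F$. Let $\sigma_E$ be the reflection in the vertical line through $E$, and $\sigma_F$ the reflection in the horizontal line through $F$. Both preserve the table. Hence $\gamma(-t)=\sigma_E\gamma(t)$ and $\gamma(2l-t)=\sigma_F\gamma(t)$, so that $\gamma(t+2l)=\sigma_F\sigma_E\gamma(t)$.

Now $\sigma_F\sigma_E$ is a half-turn about a point of $\Z^2$. So $\gamma$ has period $4l$, and the resulting oriented loop in $S_{a,b}$ is invariant under $\tau_1\tau_2$. As $\tau_1\tau_2$ acts by $-1$ on $W_1\oplus W_2$, the loop has class $0$ in $\Lambda$.
\end{proof}

Say that $(S,p)$ is \emph{$(r,n)$-looping} if time $0$ is simple, time $n$ is clear, and $\RRR(0,n)$ contains a return with $y>0$. This is an open condition, because a return is a transverse crossing. If $\hp$ lies on a closed vertical trajectory, then $(S,p)$ is $(r,n)$-looping for every small $r$ and all $n$ large in terms of $r$. By Lemma~\ref{closed}, $\MMM'$ contains such pairs.

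\subsection{Approximate exponents}\label{sec:data}

Fix a small $\e>0$. Choose an open, relatively compact set $O\subset\GGG'$ with $\mu'(O)>1-\e$. Let $\CCC$ be its projection to $\GGG$, and let $D$ be an upper bound for $\diam S+1$ on $\CCC$. Choose a continuous, compactly supported function $\varphi:\GGG'\to[0,1]$ equal to $1$ on $O$. Take $r$ so small that time $0$ is simple on the support of $\varphi$, and that for some $n'\ge1$ the $(r,n')$-looping pairs have positive $\mu'$-measure.

Let $\Delta_m(S,s,D)\subset\Lambda_m$ be the set of classes of loops made of one path of $d_0$-length at most $D$ and one path of $d_s$-length at most $D$. Put
\[
B(S,s)=\max_{m=1,2}\#\bigl(\Delta_m(S,s,D)+\Delta_m(S,s,D)\bigr).
\]
These loops have $d_0$-length $O(e^s)$ and $\Lambda_m$ has rank two. So $B(S,s)=O(e^{2s})$, uniformly on $\CCC$. Typically $B$ is much smaller.

\begin{lemma}\label{window}
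For all large $n$ there is an open set $U\subset\GGG$ with $\mu(U)>1-\e$ on which $B(S,n)\le e^{(\lambda+\e)n}$.
\end{lemma}

\begin{proof}
Let $S$ be generic, with basis $c^\pm$ of $W_m$. By Lemma~\ref{potential}, on $\Delta_m(S,n,2D)$ we have $|c^+|\le e^{\lambda n+o(n)}$ and $|c^-|=O(1)$. So the sum of this set with itself has at most $e^{\lambda n+o(n)}$ elements.

A surface $S'$ close enough to $S$ can be identified with $S$ by a map that is $2$-bi-Lipschitz for both $d_0$ and $d_n$. Then $\Delta_m(S',n,D)\subset\Delta_m(S,n,2D)$. Thus, for all large $n$, the surface $S$ is interior to the set where the desired inequality holds. Fatou's lemma concludes.
\end{proof}

Fix an integer $n$ and a set $U$ as in the lemma, with $n$ so large that for all $S\in\CCC$:
\begin{itemize}
\item $B(S,s)\le e^{3s}$ for all $s\ge n$;
\item $S$ is covered by at most $e^{\e n}$ balls of radius $r/8$.
\end{itemize}
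Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $(-1,1)$. Define
\[
h(S,p)=\varphi(S,p)\,\varphi(g_n(S,p))\,\log\sum_{(x,y)\in\RRR(0,n)}\chi\Bigl(\frac xr\Bigr)\chi\Bigl(\frac y{re^n}\Bigr)
\]
and
\[
\rho_\e=\frac1n\int h\,d\mu'.
\]
The function $h$ is continuous and compactly supported, and $0\le h\le n$. We have $e^h\le\#\RRR(0,n)$. When $(S,p)$ and $g_n(S,p)$ both lie in $O$, the number of returns with $|x|\le r/2$ and $|y|\le re^n/2$ is at most $e^h$.

From now on $S=r_\theta S_{a,b}$, with $\theta$ and $p$ typical. For $0\le\beta<1$, Lemma~\ref{typical} gives
\begin{equation}\label{eq:birkhoff}
\sum_{\beta t\le jn\le t}h(g_{jn}(S,p))=(1-\beta)\rho_\e t+o(t).
\end{equation}

\subsection{Lower bounds}

\begin{prop}\label{lower}
For $R>0$, $0<\beta<1$ and $\alpha>\lambda\beta$,
\[
N(T,R)\ge T^{\rho_\e-o(1)},\qquad N(T,T^\alpha)\ge T^{\beta+(1-\beta)\rho_\e-o(1)}.
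\]
The closure of the trajectory has Hausdorff dimension at least $1+\rho_\e$.
\end{prop}

\begin{proof}
Call $[jn,(j+1)n]$ a \emph{block} if $h(g_{jn}(S,p))>0$. Both ends of a block are simple times.

Put $t=\log T$. By equidistribution there is a time $s=t+o(t)$, with $s+n'\le t$, at which $g_s(S,p)$ is $(r,n')$-looping. Apply Lemma~\ref{adding}(b) to the blocks contained in $[\beta t,s]$, followed by $[s,s+n']$. In this last interval, choose a return with positive $y$. By \eqref{eq:birkhoff} we obtain $T^{(1-\beta)\rho_\e-o(1)}$ returns with $|x|<2rT^{-\beta}$ and $0<y<2rT$. Their $y$-coordinates are at least $6rT^\beta$ apart.

For each of them and $0\le y'\le rT^\beta$, the point $\phi_{y+y'}\hp=\phi_{y'}\psi_x\hp$ is within $d_{\beta t}$-distance $1$ of $\hp$. By \eqref{eq:holder}, its position is within $T^\alpha$ of $\pi(\hp)$ for large $T$. This proves the second inequality. For the first, keep only $y'\le R/2$ and let $\beta\to0$.

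Now choose a return $(x_j,y_j)\in\RRR(jn,(j+1)n)$ for every block, and let $K$ be the set of all sums $\sum x_j$. By Lemma~\ref{adding}(b), the closure of the trajectory contains a copy of $K\times[0,r]$.

By Lemma~\ref{adding}(a) and \eqref{eq:tails}, two choices which first differ at $j$ give sums more than $6re^{-(j+1)n}$ apart. Make the choices independently and uniformly. By \eqref{eq:birkhoff}, the resulting measure on $K$ gives mass at most $e^{-\rho_\e kn+o(k)}$ to each interval of length $6re^{-kn}$. The mass distribution principle gives $\dim(K\times[0,r])\ge1+\rho_\e$.
\end{proof}

\subsection{Upper bounds}

Fix $0<\beta<1$. For an integer $t$, define
\[
V_t(\hp)=\bigl\{\hq\in\hS:|\pi(\hq)-\pi(\hp)|\le e^{\lambda\beta t},\ |u(\hq)-u(\hp)|\le e^{(-\lambda+\e)t}\bigr\}.
\]

\begin{prop}\label{area}
For typical $\theta$ and almost every $p$,
\[
\area V_t(\hp)\le\exp\bigl(-(1-\beta)(1-\rho_\e)t+26\e t+o(t)\bigr).
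\]
\end{prop}

\begin{proof}
\emph{Step 1: a partition.}
Let $t_0<\dots<t_k$ be the multiples of $n$ in $[\beta t,t]$ with $S_{t_i}\in\CCC$. Then $t_0=\beta t+o(t)$ and $t_k=t+o(t)$. For each $i$, partition $S$ into at most $e^{\e n}$ Borel cells, each contained in a $d_{t_i}$-ball of radius $r/8$.

Fix $\ho$. Join $o$ to each $q\in S$, measurably in $q$, by a path $\gamma_i(q)$ of $d_{t_i}$-length at most $D$. We take a fixed path to the center of the ball attached to the cell of $q$, followed by a path of length at most $r/8$. Let $\xi_i(\hq)\in\Lambda$ carry the endpoint of the lift of $\gamma_i(q)$ from $\ho$ to $\hq$.

Let $\PPP$ be the partition of $\hS$ according to the $k+1$ cells containing $q$ and the values $\xi_0(\hq),\dots,\xi_k(\hq)$. The group $\Lambda$ permutes its atoms. Each atom has $d_{t_i}$-diameter at most $r/4$, for every $i$.

Since $d_{t_i}(\hq,\xi_i(\hq)\ho)\le D$, the estimate \eqref{eq:holder} gives
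\begin{equation}\label{eq:address}
\begin{aligned}
|\pi_m(\hq)-\pi_m(\ho)-f_m(\xi_i(\hq))|&\le e^{\lambda t_i+o(t)},\\
|u_m(\hq)-u_m(\ho)-c_m(\xi_i(\hq))|&\le e^{-\lambda t_i+o(t)}.
\end{aligned}
\end{equation}
The difference $\eta_i=\xi_i-\xi_{i+1}$ is the class of the loop $\gamma_{i+1}(q)\gamma_i(q)^{-1}$. Its projection $\eta_i^m$ to $\Lambda_m$ therefore lies in
\[
A_i^m=\Delta_m(S_{t_i},t_{i+1}-t_i,D).
\]

\emph{Step 2: each $V_t(\hp)$ meets at most $e^{23\e t+o(t)}$ atoms, uniformly in $\hp$.}
There are at most $e^{\e t+o(t)}$ sequences of cells.

Next we count the values of $\xi_k$ on $V_t(\hp)$. By \eqref{eq:address}, the difference of two such values, projected to $\Lambda_m$, lies in a box
\[
|f_m|\le e^{\lambda t+o(t)},\qquad|c_m|\le e^{(-\lambda+\e)t+o(t)}.
\]
By \eqref{eq:loops} at time $t_k$, we may take this box to contain generators of $\Lambda_m$. A symmetric convex set which spans a planar lattice contains a number of lattice points at most proportional to its area. So $\xi_k$ takes at most $e^{2\e t+o(t)}$ values on $V_t(\hp)$.

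Fix $\xi_k$ and $m$. It remains to count the sequences $(\eta_i^m)_{0\le i<k}$. We have $\xi_0=\xi_k+\sum\eta_i$. By \eqref{eq:address} with $i=0$, the number $f_m(\sum\eta^m_i)$ lies in a fixed interval of length $L=e^{\lambda\beta t+o(t)}$. We take $L$ larger than the error in the first line of \eqref{eq:address} for $i=0$.

We claim that the set $\Sigma=f_m(A_0^m+\dots+A_{k-1}^m)$ contains
\[
M\ge e^{\lambda(1-\beta)t+o(t)}
\]
points pairwise more than $L$ apart. Indeed, \eqref{eq:loops} gives a loop at $o$ of $d_{t_k}$-length at most $2D$ along whose lift $\pi_m$ sweeps an interval of length at least $\|f_m\|_{t_k}=e^{\lambda t+o(t)}$. Along this lift $\xi_k$ takes boundedly many values, because $S_{t_k}\in\CCC$. By \eqref{eq:address}, the interval is covered by boundedly many translates of the $L$-neighborhood of $\Sigma$. The claim follows.

For each of these $M$ points, fix a representation $f_m(\sum\eta'_i)$ with $\eta_i'\in A_i^m$. Consider the map
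\[
\bigl((\eta_i^m),(\eta'_i)\bigr)\longmapsto(\eta_i^m+\eta'_i)\in\prod_{i<k}(A_i^m+A_i^m).
\]
It is injective. The value of $f_m$ on the sum of the image determines which of the $M$ points was used, hence $(\eta_i')$, hence $(\eta_i^m)$. The number of sequences $(\eta_i^m)$ is thus at most
\[
M^{-1}\prod_{i<k}B(S_{t_i},t_{i+1}-t_i).
\]
A factor is at most $e^{(\lambda+\e)n}$ when $t_{i+1}-t_i=n$ and $S_{t_i}\in U$. By equidistribution, the other intervals $[t_i,t_{i+1}]$ have total length at most $3\e t+o(t)$. They contribute at most $e^{9\e t+o(t)}$. The factors $e^{\lambda(1-\beta)t}$ cancel, leaving at most $e^{10\e t+o(t)}$ sequences for each $m$. The total exponent is $\e+2\e+20\e$, as asserted.

\emph{Step 3: mass transport.}
Let $\PPP(\hp)$ be the atom of $\hp$. The relation $\hq\in V_t(\hp)$ is symmetric and $\Lambda$-invariant. Unfolding the integral over a fundamental domain of $\Lambda$, we get
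\[
\int_S\frac{\area V_t(\hp)}{\area\PPP(\hp)}\,dp
=\int_S\int_{V_t(\hq)}\frac{d\hp}{\area\PPP(\hp)}\,dq\le e^{23\e t+o(t)},
\]
since each atom contributes at most $1$ to the inner integral. By Markov's inequality and the Borel--Cantelli lemma, for almost every $p$,
\[
\area V_t(\hp)\le e^{24\e t+o(t)}\area\PPP(\hp).
\]

\emph{Step 4: the area of an atom.}
Let $p$ be typical, and let $s_0<\dots<s_l$ be those $t_i$ for which $g_{t_i}(S,p)\in O$. They are simple times, with $s_0=\beta t+o(t)$ and $s_l=t+o(t)$. Each $\hq\in\PPP(\hp)$ can be written, for every $i\le l$, as
\[
\hq=\psi_{x_i}\phi_{y_i}\hp,\qquad|x_i|\le\tfrac r4e^{-s_i},\quad|y_i|\le\tfrac r4e^{s_i}.
\]
Apply $\phi_{-y_i}\psi_{-x_{i+1}}$ to $\hq$. Using the expression of index $i+1$, we get $\phi_{y_{i+1}-y_i}\hp$. Computing in the rectangle of time $s_i$, we get $\psi_{x_i-x_{i+1}}\hp$. So $(x_i-x_{i+1},y_{i+1}-y_i)$ is a return, with coordinates bounded by $\frac r2e^{-s_i}$ and $\frac r2e^{s_{i+1}}$.

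If $s_{i+1}-s_i=n$, there are at most $\exp h(g_{s_i}(S,p))$ such returns. Otherwise there are at most $e^{s_{i+1}-s_i}$, by Lemma~\ref{adding}(a), and these longer intervals have total length at most $2\e t+o(t)$.

Once all these returns are fixed, so is $x_0-x_l$. Then $(x_0,y_0)$ lies in a rectangle of area at most $e^{s_0-s_l}$. By \eqref{eq:birkhoff},
\[
\area\PPP(\hp)\le\exp\bigl(-(1-\beta)t+(1-\beta)\rho_\e t+2\e t+o(t)\bigr).
\]
Together with Step 3, this proves the proposition.
\end{proof}

\subsection{End of the proof}

Let $0\le\alpha<\lambda\beta$. Given $T$, choose an integer $t\ge\log T$ with $t\sim\log T$ and $S_t\in\CCC$. Let $J\subset[0,T]$ be the set of times counted by $N(T,T^\alpha)$.

Since $u$ is constant along the trajectory, \eqref{eq:holder} shows that $(x,y)\mapsto\psi_x\phi_y\hp$ sends $[-e^{-t},e^{-t}]\times J$ into $V_t(\hp)$ for large $T$. This map is defined almost everywhere and locally preserves area. Its multiplicity is bounded, because on a surface of $\CCC$ a horizontal and a vertical segment of length at most $2$ cross a bounded number of times. Proposition~\ref{area} gives
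\begin{equation}\label{eq:upper}
N(T,T^\alpha)\le T^{\beta+(1-\beta)\rho_\e+26\e+o(1)}.
\end{equation}

Likewise, consider the part of the full trajectory of $\hp$ whose position lies in a fixed bounded set. By \eqref{eq:holder}, its $e^{-t}$-neighborhood for $d_0$ is contained in $V_t(\hp)$ for large $t$. So the closure of its projection to the table has upper box dimension at most $2-(1-\beta)(1-\rho_\e)+26\e$.

Let $\beta\to0$ through rational values and compare with Proposition~\ref{lower}. The lower and upper limits of $\log N(T,R)/\log T$ lie in $[\rho_\e,\rho_\e+26\e]$. So does the Hausdorff dimension of the closure minus one. Letting $\e\to0$ along a sequence, we find that all these numbers equal $\rho=\lim\rho_\e$. This number depends only on $\MMM$, and for any choices made as in \S\ref{sec:data},
\begin{equation}\label{eq:rho}
\frac1n\int h\,d\mu'\le\rho\le\frac1n\int h\,d\mu'+26\e.
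\end{equation}

For $0<\alpha<\lambda$, let $\beta$ tend to $\alpha/\lambda$ from below in Proposition~\ref{lower} and from above in \eqref{eq:upper}. This gives the exponent $\rho+(1-\rho)\alpha/\lambda$. The case $\alpha=0$ has been treated, and $\alpha=\lambda$ follows from monotonicity and $N\le T$. \qed

\section{Proof of Theorems \ref{exceptional} and \ref{closures}}\label{sec:porous}

Theorem~\ref{exceptional} gives $\rho\ge\rho_0>0$, and Theorem~\ref{closures} gives $1+\rho\le\delta_1<2$. So they also complete the proof of Theorem~\ref{main}.

\subsection{Two lemmas}

\begin{lemma}\label{minimal}
Let $S\in\GGG$ have no horizontal saddle connection, and let $\delta>0$. There are $\ell$ and a neighborhood of $S$ on which every horizontal segment of length $\ell$ meets every vertical segment of length $\delta$.
\end{lemma}

\begin{proof}
Otherwise there are surfaces tending to $S$ with horizontal segments of lengths tending to infinity, each missing a vertical segment of length $\delta$. A subsequence converges to a bi-infinite horizontal path on $S$ and a vertical path of length $\delta$, possibly passing through singularities. The horizontal path meets a singularity at most once, so it contains a regular ray. By minimality, this ray crosses the interior of a regular piece of the vertical path. Such a crossing persists on nearby surfaces, a contradiction.
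\end{proof}

\begin{lemma}\label{porous}
Given $0<\delta<\ell$ and $A$, there is $\kappa>0$ with the following property. Let $s_{j+1}\ge s_j+1$ for all $j$, and $s_j\le Aj$ for large $j$. Let $G_j$ be subsets of an interval $I$. Suppose that each subinterval of length $\ell e^{-s_j}$ contains an interval of length $\delta e^{-s_j}$ included in $G_j$. Then:
\begin{itemize}
\item almost every point of $I$ lies in $G_j$ for a set of $j$ of lower density at least $\kappa$;
\item $I\setminus\bigcup_jG_j$ has Hausdorff dimension at most $1-\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $I$ is dyadic, and discard finitely many $j$. Choose an integer $w$ with $2^w\ge4\ell/\delta$. Keep every $(w+1)$-th index and renumber. Define $m_j$ by $\ell e^{-s_j}\le2^{-m_j}<2\ell e^{-s_j}$. Then $m_{j+1}\ge m_j+w$, and $m_j+w\le A'j$ for large $j$, with $A'$ depending only on $A$ and $w$.

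In each dyadic interval of generation $m_j$, select one of generation $m_j+w$ contained in $G_j$. The unions of the selected intervals, for $j=1,2,\dots$, are independent events of probability $2^{-w}$. The law of large numbers gives the first point.

The complement of the first $j$ events is a union of dyadic intervals of generation $m_j+w$, of total length $(1-2^{-w})^j|I|$. These covers give the second point.
\end{proof}

\subsection{Exceptional directions}

\begin{proof}[Proof of Theorem \ref{exceptional}]
Let $\NNN\subset\GGG$ be an affine invariant submanifold containing some $S_{a,b}$. By Lemma~\ref{closed}, it contains a surface $S^*$ whose cover has a closed vertical trajectory. After a shear fixing the vertical direction, we may assume that $S^*$ has no horizontal saddle connection.

For suitable $r$ and $n\ge1$, every surface near $S^*$ contains a square of fixed size made of $(r,n)$-looping points. By Lemma~\ref{minimal}, there are $0<\delta<\ell$ and a neighborhood $\UUU$ of $S^*$ on which every horizontal segment of length $\ell$ contains a segment of length $\delta$ made of looping points.

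Apply (D) to a continuous function with values in $[0,1]$, supported in $\UUU$ and positive at $S^*$, taking for $\e$ half its integral. Let $S_{a,b}\in\NNN$ lie outside the finitely many exceptional submanifolds. For $\theta$ outside a set of dimension at most $\delta_\NNN<1$, the geodesic of $S=r_\theta S_{a,b}$ then visits $\UUU$ with lower density at least $\e$. We can therefore choose visit times with $s_{j+1}\ge s_j+n$ and, for large $j$, $s_j\le Aj$. Here $A$ depends only on $\NNN$.

Apply Lemma~\ref{porous} on each horizontal segment of $S$, with $G_j$ the set of $p$ such that $g_{s_j}(S,p)$ is looping. By Fubini's theorem, almost every $p\in S$ lies in $G_j$ for a set of $j$ of lower density at least $\kappa$.

Fix such a $p$ and an index $j_0$. Apply Lemma~\ref{adding}(b) to the intervals $[s_j,s_j+n]$ with $p\in G_j$, $j\ge j_0$ and $s_j+n\le\log T$. In each of them, choose either $(0,0)$ or a return with positive $y$. This produces at least $T^{\kappa(\log2)/A-o(1)}$ returns, with $0\le y\le2rT$ and $|x|<2re^{-s_{j_0}}$. Their $y$-coordinates are at least $6r$ apart. Since $j_0$ is arbitrary, $p$ is recurrent on $X_{a,b}$, and $N(T,R)\ge T^{\kappa(\log2)/A-o(1)}$ for every $R>0$.

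Start with $\NNN=\GGG$, and repeat the argument for each exceptional submanifold which contains some $S_{a,b}$. The dimension drops at each step, so only finitely many $\NNN$ occur. Take the largest $\delta_\NNN$ for $\delta_0$, and the smallest exponent for $\rho_0$.
\end{proof}

\subsection{Orbit closures}

\begin{proof}[Proof of Theorem \ref{closures}]
Let $\theta$ be typical. The map $(\pi,u):\hS\to\R^4$ is proper, because it is equivariant for an embedding of $\Lambda$ as a lattice. So each level set of $u$ has closed image in $X_{a,b}$, and every trajectory lies in such an image. Level sets are invariant under the vertical flow. It therefore suffices to show that each set $\{u_1=v\}$ meets each horizontal segment in dimension at most $1-\kappa$, with $\kappa>0$ depending only on $\MMM$.

Let $\omega(l)$ be the supremum of the oscillation of $u_1$ on horizontal segments of $d_0$-length $l$. The function $\omega$ is nondecreasing and subadditive. It is positive, since otherwise $u_1$ would be constant and $c_1$ would vanish. By \eqref{eq:holder}, $\omega(e^{-t})\le e^{-\lambda t+o(t)}$.

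By Lemma~\ref{minimal}, there are $\delta$, $\ell$ and an open set $\UUU$ with $\mu(\UUU)>9/10$ on which:
\begin{itemize}
\item all saddle connections are longer than $3\delta$;
\item every horizontal segment of length $\ell$ meets every vertical segment of length $\delta$.
\end{itemize}
On such a surface, any horizontal segment of length $\delta$ is the top or the bottom of an immersed square without singularities. Otherwise, pushing it up and down would produce a saddle connection of length at most $\sqrt5\,\delta$. Every horizontal segment of length $\ell+2\delta$ crosses this square from side to side.

Now $u_1$ is equivariant and constant on verticals. So when $S_s\in\UUU$, it has oscillation at least $\omega(\delta e^{-s})$ on \emph{every} horizontal segment of $d_0$-length $(\ell+2\delta)e^{-s}$.

Consider the ratios $\omega(\delta e^{-s})/\omega(\delta e^{-s-10})$ for $s=0,10,20,\dots$ Each lies in $[1,e^{10}+1]$, and the product of the first $k$ is at least $e^{10\lambda k+o(k)}$. Hence the ratio is at least $3$ for a set of indices of lower density at least
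\[
\frac{10\lambda-\log3}{\log(e^{10}+1)}>\frac12.
\]
By Lemma~\ref{typical}, for a set of indices of lower density at least $2/5$ we have in addition $S_s\in\UUU$.

At such a time $s$, every horizontal segment of length $(\ell+2\delta)e^{-s}$ contains a point where
\[
|u_1-v|\ge\tfrac12\omega(\delta e^{-s})>\omega(\delta e^{-s-10}).
\]
It therefore contains a segment of length $\delta e^{-s-10}$ on which $u_1\ne v$. The second point of Lemma~\ref{porous}, with $A=30$, gives the required $\kappa$. We take $\delta_1=2-\kappa$.
\end{proof}

\section{Proof of Corollary \ref{parameters}}

By McMullen's classification \cite{Mc}, every proper affine invariant submanifold of $\HHH(2)$ is a closed orbit. The same then holds in its finite cover $\GGG$. The surface $Y_{a,b}$ has a closed orbit, that is, it is a Veech surface, only for countably many $(a,b)$, all rational or quadratic (see \cite{Ca}, or \cite[\S2]{DHL}). For all other parameters $\MMM=\GGG$. Since $\rho$ depends only on $\MMM$, the first point follows.

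Let $\MMM_i$ be pairwise distinct closed orbits of wind-tree surfaces, with measures $\mu_i$ and exponents $\rho_i$. By \cite[Theorem 2.3]{EMM}, any sequence of affine measures has a subsequence converging to the measure of an affine invariant submanifold which contains all but finitely many of their supports. Here that submanifold can only be $\GGG$. So $\mu_i$ converges to the measure $\mu$ of $\GGG$, and $\mu_i'\to\mu'$.

Fix $\e$ and make the choices of \S\ref{sec:data} for $\GGG$. The only requirements which involve the measure are that $O$ and $U$ have measure greater than $1-\e$, and that the looping pairs have positive measure. These are strict lower bounds on the measures of open sets, so they hold for $\mu_i$ when $i$ is large.

Thus \eqref{eq:rho} applies to both $\rho_i$ and $\rho_*$, with the same continuous, compactly supported function $h$. It follows that $\limsup_i|\rho_i-\rho_*|\le26\e$. As $\e$ is arbitrary, $\rho_i\to\rho_*$, which is the second point. \qed

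\begin{thebibliography}{AAEKMU}

\bibitem[AAEKMU]{AAEKMU} H.~Al-Saqban, P.~Apisa, A.~Erchenko, O.~Khalil, S.~Mirzadeh, C.~Uyanik, \textit{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. 23 (2021); arXiv:1711.10542.

\bibitem[AvHu]{AvHu} A.~Avila, P.~Hubert, \textit{Recurrence for the wind-tree model}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 1--11.

\bibitem[Ba]{Ba} S.~Barazer, \textit{Average diffusion rate of Ehrenfest wind-tree billiards}, arXiv:2312.12126.

\bibitem[BLPS]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, O.~Schramm, \textit{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999).

\bibitem[Ca]{Ca} K.~Calta, \textit{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004).

\bibitem[ChEs]{ChEs} J.~Chaika, A.~Eskin, \textit{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015); arXiv:1305.1104.

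\bibitem[De]{De} V.~Delecroix, \textit{Divergent trajectories in the periodic wind-tree model}, J. Mod. Dyn. 7 (2013); arXiv:1107.2418.

\bibitem[DHL]{DHL} V.~Delecroix, P.~Hubert, S.~Leli\`evre, \textit{Diffusion for the periodic wind-tree model}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014); arXiv:1107.1810.

\bibitem[EhEh]{EhEh} P.~and T.~Ehrenfest, \textit{Begriffliche Grundlagen der statistischen Auffassung in der Mechanik}, Encykl. d. Math. Wissensch. IV 2 II (1912).

\bibitem[EsMi]{EsMi} A.~Eskin, M.~Mirzakhani, \textit{Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \textit{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[FrHu]{FrHu} K.~Fr\k{a}czek, P.~Hubert, \textit{Recurrence and non-ergodicity in generalized wind-tree models}, Math. Nachr. 291 (2018); arXiv:1506.05884.

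\bibitem[FrUl]{FrUl} K.~Fr\k{a}czek, C.~Ulcigrai, \textit{Non-ergodic $\Z$-periodic billiards and infinite translation surfaces}, Invent. Math. 197 (2014).

\bibitem[Ga]{Ga} A.~Garsia, \textit{Entropy and singularity of infinite convolutions}, Pacific J. Math. 13 (1963).

\bibitem[HaWe]{HaWe} J.~Hardy, J.~Weber, \textit{Diffusion in a periodic wind-tree model}, J. Math. Phys. 21 (1980), 1802--1808.

\bibitem[HLT]{HLT} P.~Hubert, S.~Leli\`evre, S.~Troubetzkoy, \textit{The Ehrenfest wind-tree model: periodic directions, recurrence, diffusion}, J. Reine Angew. Math. 656 (2011); arXiv:0912.2891.

\bibitem[MMY]{MMY} S.~Marmi, P.~Moussa, J.-C.~Yoccoz, \textit{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005).

\bibitem[Mc]{Mc} C.~McMullen, \textit{Dynamics of $\SL_2(\R)$ over moduli space in genus two}, Ann. of Math. 165 (2007).

\bibitem[Ru]{Ru} I.~Ruzsa, \textit{Sumsets and structure}, in Combinatorial number theory and additive group theory, Birkh\"auser, 2009.

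\bibitem[Tu]{Tu} Y.~Tumarkin, \textit{Invariant sets for the wind-tree model}, arXiv:2510.10760.

\end{thebibliography}
\end{document}
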